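\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\sw}{\mathsf w}
\newcommand{\sH}{\mathsf H}
\newcommand{\sd}{\mathsf d}
\newcommand{\bx}{\mathbf x}
\newcommand{\jb}[1]{\langle #1\rangle}
\allowdisplaybreaks[2]

\begin{document}

\title{A linear upper bound on the critical temperature shift\\ for dilute Bose gases}
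\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the critical temperature of a three-dimensional Bose gas with scattering length $a$ and small density $\rho$ satisfies
\[
 T_c(\rho)/T_c^{(0)}(\rho)\le 1+C_*\,a\rho^{1/3},
\]
where $C_*$ is a universal constant. The interaction is any even nonnegative potential of finite range, hard cores included. The bound has the order conjectured for the true shift. It replaces the bounds of order $\sqrt{a\rho^{1/3}}$ of Seiringer--Ueltschi and Nam--Nguyen--Stuhl--Suhov, and it disproves the square-root law proposed by Huang. The proof controls the one-particle density matrix without the restriction to fugacities below one, by means of a Dyson equation that holds uniformly over repulsive external fields.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%

A weak repulsion is expected to raise the condensation temperature of a homogeneous Bose gas by an amount proportional to the scattering length. The available rigorous bounds \cite{SU,NNSS} allow a much larger increase, proportional to its square root. In this paper we obtain an upper bound of the expected order.

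\subsection{The setting}

We use the model and the definitions of \cite{NNSS}, in units with $\hbar=k_B=1$ and particle mass $1/2$. Let $U:\RR^3\to[0,\infty]$ be even, zero for $|x|>R_0$, and continuous wherever it is finite. Its scattering length $a$, assumed positive, is given by
\[
 8\pi a=\inf_{\psi\in H^1(\RR^3)}\int\bigl(2|\nabla\psi|^2+U|1-\psi|^2\bigr).
\]
In a bounded open set $\Lambda$, the Hamiltonian of $N$ bosons is
\[
 H_{\Lambda,N}=-\sum_{i=1}^N\Delta_i+\sum_{i<j}U(x_i-x_j),
\]
with Dirichlet boundary conditions. An unbounded $U$ is treated as the increasing limit of its truncations. At temperature $T=1/\beta$ and fugacity $z$, put $\cZ_\Lambda(\beta,z)=\sum_{N\ge0}z^N\Tr e^{-\beta H_{\Lambda,N}}$. When this is finite, we denote by
\[
 \gamma_{\Lambda,\beta}(x,y;z)=\langle a^*(x)a(y)\rangle,\qquad
 \varrho_{\Lambda,\beta}(z)=\frac1{|\Lambda|}\int_\Lambda\gamma_{\Lambda,\beta}(x,x;z)\,dx
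\]
the one-particle density matrix and the density of the grand-canonical Gibbs state.

Let $\Lambda_L=(-L/2,L/2)^3$. The critical temperature $T_c(\rho)$ is the supremum of those $T$ for which there are fugacities $z_L$ with $\varrho_{\Lambda_L,\beta}(z_L)\to\rho$ and
\[
 \limsup_{r\to\infty}\ \limsup_{L\to\infty}\ \sup_{|x-y|\ge r}\gamma_{\Lambda_L,\beta}(x,y;z_L)>0 .
\]
For the ideal gas it equals $T_c^{(0)}(\rho)=4\pi(\rho/\zeta(3/2))^{2/3}$. We also write
\[
 p_t(x)=(4\pi t)^{-3/2}e^{-|x|^2/(4t)},\qquad \lambda=\sqrt{4\pi\beta},\qquad g_s(z)=\sum_{n\ge1}n^{-s}z^n .
\]

\subsection{Main results}

A shift linear in $a$ was suggested by Lee and Yang \cite{LY}. Baym, Blaizot, Holzmann, Lalo\"e and Vautherin \cite{Baym} argued from the critical fluctuations that
\begin{equation}\label{linear-law}
 T_c(\rho)/T_c^{(0)}(\rho)=1+(c_{\rm lin}+o(1))\,a\rho^{1/3},
\end{equation}
and simulations of the effective field theory give $c_{\rm lin}\approx1.3$ \cite{AM,KPS}. Huang \cite{Huang} predicted instead a relative shift $C_{\rm H}\sqrt{a\rho^{1/3}}$, with $C_{\rm H}=3.52\ldots$.

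Seiringer and Ueltschi \cite{SU} proved an upper bound of square-root order, with coefficient about $5.09$. Nam, Nguyen, Stuhl and Suhov \cite{NNSS} recently lowered the coefficient to $C_{\rm H}$. To our knowledge this is the best previous bound, and it is compatible with both predictions. In related directions, the $\Phi^4_3$ measure on a torus has been derived from a Bose gas in a semiclassical limit \cite{NZZ}, and condensation of the dilute hard-sphere gas at sufficiently low positive temperature has been announced in \cite{OAI}. Our main result is the following.

\begin{theorem}[Critical-temperature shift]\label{theo-temperature}
There is a universal constant $C_*$ with the following property. For every $U$ as above there is $\rho_0>0$ such that, if
\begin{equation}\label{range}
 0<\rho<\rho_0\qquad\text{and}\qquad \vartheta:=\frac{T}{T_c^{(0)}(\rho)}-1\ge C_*\,a\rho^{1/3},
\end{equation}
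then every family of Gibbs states with $\varrho_{\Lambda_L,\beta}(z_L)\to\rho$ satisfies, for all large $L$,
\begin{equation}\label{decay}
 \gamma_{\Lambda_L,\beta}(x,y;z_L)\le Be^{-A|x-y|},
\end{equation}
with $A,B>0$ independent of $L$. For $\vartheta\le1$ one can take $A=\vartheta\rho^{1/3}/8$ and $B=C_*\rho$. In particular,
\begin{equation}\label{main}
 T_c(\rho)\le T_c^{(0)}(\rho)\bigl(1+C_*\,a\rho^{1/3}\bigr),\qquad 0<\rho<\rho_0 .
\end{equation}
\end{theorem}

Thus Huang's law is false, as is every positive shift of order $(a\rho^{1/3})^\alpha$ with $\alpha<1$. If \eqref{linear-law} holds with $c_{\rm lin}>0$, then \eqref{main} is optimal up to the value of $C_*$. We do not identify the best constant, and we prove no lower bound on $T_c$.

\subsection{The strategy}

Put $\eps=a/\sqrt\beta$. As in \cite{SU}, we look for a fugacity at which correlations decay and the density exceeds $\rho$. In \cite{SU,NNSS} the decay comes from domination by the ideal gas, which requires $z<1$. The transition, however, is expected at a positive value of $\log z$ of order $\eps$, and a linear bound requires coming within $O(\eps^2)$ of that value.

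We follow the plan of Brydges, Fr\"ohlich and Sokal \cite{BFS} for the $\varphi^4_3$ field, which was adapted to polymers in \cite{BFF}. One assumes a rough bound on the two-point function, derives from it a second-order Dyson equation, uses the equation to improve the bound, and concludes by continuity. In \cite{BFS} the equation rests on correlation inequalities, which we do not have for the Bose gas. Three ingredients take their place.

First, we assume the rough bound simultaneously for all repulsive external fields. A fixed trajectory acts on the rest of the gas as such a field, so the assumption controls any number of trajectories. It also controls the interaction induced through the gas, by a contracting recursion. Recursions over inhomogeneous activities were used for classical gases by Michelen and Perkins \cite{MP}.

Second, the improved bound must then be proved for every field. This is not automatic: a field depletes the gas around it and so lowers the repulsion felt by a particle. We show, by an inequality of Hardy type for a killed random walk, that this gain is controlled by the killing that causes it.

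Third, we regard a collision as an integral operator between two spaces of Brownian bridges. Its norm is of order $\eps$, also for hard cores, so no expansion in $U$ is needed.

Section~\ref{sec-density} carries out this program. Section~\ref{sec-temperature} deduces Theorem~\ref{theo-temperature}.

%%%%%%%%%%%%%%%%%%%%%
\section{Bounds on the density matrix}\label{sec-density}
%%%%%%%%%%%%%%%%%%%%%

The next theorem compares the gas with an ideal gas of correlation length $\sqrt\beta/m$, for lengths up to a constant times $\beta/a$.

\begin{theorem}[Comparison with the ideal gas]\label{theo-density}
There are universal constants $K_0,C_0$, and for every $U$ a number $\beta_0$, such that the following holds. Let $\beta\ge\beta_0$, $\eps=a/\sqrt\beta$ and $K_0\eps\le m\le1$. Then there is a fugacity $z_m$, with $|z_m-e^{-m^2}|\le C_0\eps$, such that for all bounded open $\Lambda$ and $0<z\le z_m$ the partition function is finite and
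\begin{equation}\label{thm-decay}
 \gamma_{\Lambda,\beta}(x,y;z)\le C_0\beta^{-3/2}e^{-m|x-y|/(4\sqrt\beta)} .
\end{equation}
Moreover,
\begin{align}
 \limsup_{L\to\infty}\Bigl|\gamma_{\Lambda_L,\beta}(x,y;z_m)-\sum_{n\ge1}e^{-m^2n}p_{n\beta}(x-y)\Bigr|
 &\le C_0\eps\beta^{-3/2}e^{-m|x-y|/(4\sqrt\beta)},\label{thm-kernel}\\
 \limsup_{L\to\infty}\bigl|\lambda^3\varrho_{\Lambda_L,\beta}(z_m)-g_{3/2}(e^{-m^2})\bigr|&\le C_0\eps .\label{thm-density}
\end{align}
\end{theorem}

We need one fact from scattering theory. If $K_t$ is the kernel of $e^{2t\Delta}-e^{t(2\Delta-U)}$, then
\[
 \frac1{8\pi t}\iint K_t(x,y)\,dx\,dy\longrightarrow a\qquad(t\to\infty);
\]
see \cite[Section V]{SU} and \cite[Lemma 2.4]{NNSS}. In the rest of this section we measure lengths in units of $\sqrt\beta$. This sets the inverse temperature equal to one and replaces $U$ by $\beta U(\sqrt\beta\,\cdot)$, of range $r=R_0/\sqrt\beta$. Since $\beta\eps^{3/2}\to\infty$, we can choose $\beta_0$ so that, for the rescaled potential,
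\begin{equation}\label{scattering}
 r^2\le\eps^{3/2},\qquad \iint K_t\le16\pi\eps t\quad\text{for }t\ge\eps^{3/2}.
\end{equation}
We write $X\lesssim Y$ for $X\le CY$ with a universal constant $C$. These constants do not depend on $K_0$, which is taken large. We put $z_0=e^{-m^2}$ and $p=p_1$. Operators are identified with their kernels, and a function of one variable with the corresponding convolution kernel.

\subsection{Feynman--Kac representation with an external field}

A \emph{leg} is a continuous map $\ell:[0,1]\to\RR^3$. Let $\PP_{xu}$ be the law of the Brownian bridge from $x$ to $u$ for the generator $\Delta$, and put $W_{xu}=p(x-u)\PP_{xu}$ and $W=\iint W_{xu}\,dx\,du$. A \emph{path} $\omega=(\ell_1,\dots,\ell_n)$ is a sequence of consecutive legs. The symbol $\int_{x\to y}d\omega$ is the sum over $n\ge0$ of the unnormalized Wiener integrals over paths from $x$ to $y$. The empty path contributes $\delta(x-y)$. For two legs, set
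\[
 f(\ell,\ell')=1-\exp\Bigl(-\int_0^1U(\ell(t)-\ell'(t))\,dt\Bigr).
\]
Define $f^-$ and $f^+$ in the same way from the intervals $[0,\frac12]$ and $[\frac12,1]$.

Fix $\Lambda$. A \emph{field} is a measurable function $h$ on legs that vanishes on legs leaving $\Lambda$ and satisfies
\begin{equation}\label{field}
 h^-h^+\le h\le\min(h^-,h^+)
\end{equation}
for some $[0,1]$-valued measurable functions $h^-$ and $h^+$ of the first and the second half of the leg, respectively. The indicator $1_\Lambda$ of staying in $\Lambda$ is a field. Property \eqref{field} is stable under products. For $0\le t\le1$ it holds for the constant $t$, and for $1-tf(\ell,\cdot)$ with $h^\pm=1-tf^\pm(\ell,\cdot)$. Hence the class $\cF_s$ of fields bounded by $s$ is preserved by multiplication with these functions.

For a finite family $A$ of legs, put
\[
 \mathsf v_h(A)=\prod_{\ell\in A}zh(\ell)\prod_{\{\ell,\ell'\}\subset A}(1-f(\ell,\ell')),\qquad
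 h_A=h\prod_{\ell\in A}(1-f(\ell,\cdot)).
\]
Let $\mu$ be the measure on closed paths that equals $n^{-1}\int dx\int_{x\to x}d\omega$ on paths with $n\ge1$ legs. Set
\[
 Z(h)=\sum_{k\ge0}\frac1{k!}\int\mathsf v_h(\omega_1\cup\dots\cup\omega_k)\prod_i\mu(d\omega_i).
\]
When $Z(h)<\infty$, we write $\jb{\cdot}_h$ for expectation in this gas of loops, and define
\[
 \sw_h(A)=\mathsf v_h(A)\frac{Z(h_A)}{Z(h)},\qquad
 G_h(x,y)=\int_{x\to y}\sw_h(\omega)\,d\omega=\delta(x-y)+\gamma_h(x,y).
\]
By the Feynman--Kac formula \cite{Ginibre,SU}, $Z(t1_\Lambda)$ and $\gamma_{t1_\Lambda}$ are the partition function and the density matrix at fugacity $tz$. The definitions give
\begin{equation}\label{chain}
 \sw_h(A\cup A')=\sw_h(A)\,\sw_{h_A}(A'),\qquad \sw_h(A)\le z^{|A|}.
\end{equation}
For one leg, $\sw_h(\ell)=zh(\ell)R_h(\ell)$ with $R_h(\ell)=Z(h_\ell)/Z(h)\le1$. Therefore
\begin{equation}\label{remove}
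 \sw_h(A\cup\ell)=zh(\ell)\,\sw_h(A)\Bigl\langle\prod_{\ell'}(1-f(\ell,\ell'))\Bigr\rangle_{h_A},
\end{equation}
where $\ell'$ runs over the legs of $A$ and of the gas. We expand such products with the inequalities
\begin{equation}\label{bonferroni}
 0\le1-\prod_i(1-f_i)\le\sum_if_i,\qquad 0\le\prod_i(1-f_i)-1+\sum_if_i\le\sum_{i<j}f_if_j ,
\end{equation}
valid for $f_i\in[0,1]$. Sums over distinct legs $\ell_1,\dots,\ell_n$ of the gas are evaluated by cutting the loops at these legs:
\begin{equation}\label{cutting}
 \sw_h(A)\Bigl\langle\sum\phi(\ell_1,\dots,\ell_n)\Bigr\rangle_{h_A}
 =\sum_{\pi\in S_n}\int\prod_iW(d\ell_i)\,\phi\,\prod_i\int_{\ell_i(1)\to\ell_{\pi(i)}(0)}\!\!d\omega_i\;
 \sw_h\Bigl(A\cup\bigcup_i(\ell_i\cup\omega_i)\Bigr).
\end{equation}
Here the choice of a root cancels the reciprocal length in $\mu$. In the same way, marking legs of an open path cuts it into these legs and the possibly empty paths between them.

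\subsection{The free kernel}

Let $P$ be convolution with $p$, and write $G^0=\sum_{n\ge0}(z_0P)^n=\delta+c$, so that $c=\sum_{n\ge1}z_0^np_n$. With $\jb x=1+|x|$, define
\[
 \theta(x)=\jb{mx}^{-4}e^{-m|x|/4},\qquad \bar b(x)=\jb x^{-1}+m,\qquad b_\alpha=\bar b^{\,\alpha}\theta,\qquad b=b_1 .
\]
For $y\in\RR^3$ we abbreviate $b_y=b(\cdot-y)$ and $\theta_y=\theta(\cdot-y)$. Since $m\le1$,
\begin{equation}\label{slow}
 m\theta\le b\le2\theta,\qquad \theta(x)\theta(y)\le\theta(x+y),\qquad b(x+w)\lesssim e^{|w|/2}b(x),\qquad e^{-|x|/2}\lesssim b(x).
\end{equation}
The third inequality also holds for $\theta$. From $|\nabla^jp_n(x)|\lesssim n^{-(3+j)/2}e^{-|x|^2/(8n)}$ and $m^2n+|x|^2/(16n)\ge m|x|/2$ we get
\begin{equation}\label{free}
 |\nabla^jc(x)|\lesssim\jb x^{-1-j}e^{-m|x|/2},\qquad j=0,1,2 .
\end{equation}
We fix a universal constant $B_0$ such that $c\le B_0b/4$.

\begin{lemma}[Convolutions]\label{lem-conv}
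For fixed $0\le\alpha,\alpha'<3$ one has $b_\alpha*b_{\alpha'}\lesssim m^{\alpha-3}b_{\alpha'}$. Also, $b_\alpha*b_{\alpha'}\lesssim m^{\alpha+\alpha'-3}\theta$ if $\alpha+\alpha'<3$, and $b_\alpha*b_{\alpha'}\lesssim b_{\alpha+\alpha'-3}$ if $\alpha+\alpha'>3$. The same holds with $\theta^2$ in place of $\theta$ throughout. In particular,
\begin{gather}
 b*b\lesssim m^{-1}\theta,\qquad b^2*b^2\lesssim b,\qquad
 b^\alpha*b^j\lesssim m^{\alpha-3}b^j\quad(\alpha=2,\tfrac52;\ j=0,1,2),\label{conv}\\
 \int b(u-v)^2\,b(v-x)\,b(v-y)\,dv\lesssim m^{-1}b(u-x)\,b(u-y).\label{triangle}
\end{gather}
\end{lemma}

\begin{proof}
If $|v|\le|x-v|$, then $\theta(v)\theta(x-v)\lesssim\theta(x)\jb{mv}^{-4}$, and symmetrically in the other case. For $|x|\ge1/m$, the factor $\bar b$ at the larger of the two arguments is $O(m)$, and the claims follow from $\int\bar b(v)^\alpha\jb{mv}^{-4}dv\lesssim m^{\alpha-3}$. This integral also gives the case $j=0$ of \eqref{conv}.

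For $|x|\le1/m$, the region $|v|\ge2/m$ contributes $O(m^{\alpha+\alpha'-3})$. The rest is $\lesssim\int_{|v|\le2/m}\jb v^{-\alpha}\jb{x-v}^{-\alpha'}dv$. Splitting at $|v|=2\jb x$ bounds this by a constant times
\[
 \jb x^{3-\alpha-\alpha'}+\int_{\jb x\le|v|\le2/m}|v|^{-\alpha-\alpha'}dv,
\]
which gives the three claims. Finally, \eqref{triangle} follows from the Cauchy--Schwarz inequality and $b^2*b^2\lesssim m^{-1}b^2$.
\end{proof}

\subsection{The two-body kernel and the choice of fugacity}

Let $\bx=(x,u)$ and $\bx'=(x',u')$ be pairs of endpoints. For a kernel $\phi(\ell,\ell')\ge0$, let $[\phi](\bx,\bx')$ be its operator norm from $L^2(\PP_{x'u'})$ to $L^2(\PP_{xu})$.

\begin{lemma}[Collision estimate]\label{lem-collision}
There is a universal $C_1$ such that, with $\Omega(\bx)=e^{C_1|x-u|}$,
\begin{equation}\label{collision}
 [f](\bx,\bx')\lesssim\eps\,\Omega(\bx)\Omega(\bx')\,e^{-100|x-x'|}\bigl(|x-x'|^{-4/3}+|u-u'|^{-4/3}\bigr).
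\end{equation}
\end{lemma}

\begin{proof}
Truncations of $U$ also satisfy \eqref{scattering}, so by monotone convergence we may take $U$ bounded. Put $d=x-x'$ and $v=(u-x)-(u'-x')$. We will prove
\begin{equation}\label{half}
 [f^-]\lesssim\eps\,e^{C|v|}e^{-100|d|}|d|^{-4/3}.
\end{equation}
This suffices, by $f\le f^-+f^+$, time reversal, and $|u-u'|\ge|d|-|v|$.

Write $\ell(s)=x+s(u-x)+Y_s$, and similarly for $\ell'$. On $[0,\frac12]$ the centered bridges $Y,Y'$ have densities at most $2^{3/2}$ with respect to Brownian motion. At the cost of this factor in the norm, we take them to be Brownian motions. The relative path is then $d+sv+\eta_s$, where $\eta=Y-Y'$ has generator $2\Delta$. Set
\[
 f_t(w)=1-e^{-\int_0^tU(w+sv+\eta_s)ds},\qquad M_t(v)=\int\EE f_t(w)\,dw .
\]
Thus $\EE f_t(w)$ is the probability that the path from $w$, killed at rate $U$, dies before time $t$. It can die only in the ball of radius $r$.

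\emph{Step 1: first moments.} The Cameron--Martin formula, the symmetry of $K_t$, and the strong Markov property at the killing time give
\[
 M_t(v)\le\iint K_t(w,w')e^{v\cdot(w'-w)/4}\le\iint K_t(w,w')\cosh\frac{v\cdot w'}2\le e^{r|v|/2+t|v|^2/2}M_t(0).
\]
Also, $M_t(v)$ is increasing and subadditive in $t$. Cutting $[0,t]$ into $\lceil1+|v|^2\rceil$ equal pieces gives $M_t(v)\lesssim e^{|v|}M_t(0)$ for $t\le1$.

When the starting point is integrated with Lebesgue measure, time reversal only changes the sign of $v$. A weight on $w$ thus becomes a weight on the final point, which we estimate by the strong Markov property at the killing time. By \eqref{scattering}, for fixed $k\ge0$ and $\eps^{3/2}\le t\le1$, this gives
\begin{equation}\label{weighted}
 \int e^{k|w|/\sqrt t}\,\EE f_t(w)\,dw\le C_ke^{k|v|}M_t(-v)\le C_k'e^{(k+1)|v|}\eps t .
\end{equation}

\emph{Step 2: a dyadic time interval.} Choose $t_0\in[\eps^{3/2},2\eps^{3/2})$ of the form $2^{-j}$. By \eqref{bonferroni}, $f^-$ is at most the sum of the corresponding kernels for the intervals $[0,t_0]$ and $[t,2t]$, where $t=t_0,2t_0,\dots,\frac14$.

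For $[t,2t]$, first fix the increments of $Y,Y'$ after time $t$, and form $f_t$ with these increments. In the variables $y=Y_t$ and $y'=Y_t'$, the operator is unitarily equivalent to the operator on $L^2(\RR^3)$ with kernel
\[
 \sqrt{p_t(y)p_t(y')}\,f_t(d+tv+y-y')\le t^{-3/2}e^{-|y-y'|^2/(16t)}f_t(d+tv+y-y').
\]
By Young's inequality its norm is at most $t^{-3/2}V$, where
\[
 V=\int e^{-|w-d-tv|^2/(16t)}f_t(w)\,dw .
\]
Cauchy--Schwarz in the increments bounds the full norm by $t^{-3/2}(\EE V^2)^{1/2}$.

We estimate $\EE V^2$ by Kac's moment argument. The product $f_t(w)f_t(w')$ is the sum of $\int_0^t(f_t(w')-f_s(w'))\,df_s(w)$ and the same term with $w,w'$ exchanged. Given the path up to time $s$, the expectation of $\int(f_t(w')-f_s(w'))\,dw'$ is at most $M_t(v)$. Hence $\EE V^2\le2M_t(v)\,\EE V$. The Gaussian in $V$ is at most $C_ke^{k|v|}e^{k(|w|-|d|)/\sqrt t}$. By \eqref{weighted} with $k=500$, the norm for $[t,2t]$ is therefore
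\[
 \lesssim e^{C|v|}\,\eps\,t^{-1/2}e^{-250|d|/\sqrt t}.
\]

\emph{Step 3: summation.} The kernel for $[0,t_0]$ is at most one, and it vanishes unless $\sup_{s\le t_0}|\eta_s|\ge|d|-r-t_0|v|$. Since $r\le\sqrt{t_0}$, its Hilbert--Schmidt norm is $\lesssim e^{C|v|}e^{-250|d|/\sqrt{t_0}}$. For $t\le1$,
\[
 e^{-250|d|/\sqrt t}\lesssim t^{2/3}|d|^{-4/3}e^{-100|d|}.
\]
As $t_0^{2/3}\le2\eps$ and the dyadic sum of $t^{1/6}$ converges, \eqref{half} follows.
\end{proof}

For a field $h$, define $P_h(x,u)=\int h\,dW_{xu}$ and $\kappa=P-P_h\ge0$, and the vertex
\[
 F_h(x,x';u,u')=z_0^2\iint h(\ell)h(\ell')f(\ell,\ell')\,W_{xu}(d\ell)\,W_{x'u'}(d\ell').
\]
Put $\widehat F_h(x,x';u,u')=F_h(x,x';u,u')+F_h(x,x';u',u)$. The first- and second-order terms of the self-energy are
\begin{align*}
 \cT_h(x,u)&=\int\widehat F_h(x,x';u,u')\,G_h(u',x'),\\
 \cS_h(x,w)&=\int\widehat F_h(x,x';u,u')\,\gamma_h(u,v)\,\gamma_h(u',v')\,F_h(v,v';w,w')\,\gamma_h(w',x'),
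\end{align*}
where all variables not shown on the left are integrated. Let $F,\cT,\cS$ be the same expressions with $h,G_h,\gamma_h$ replaced by $1,G^0,c$. Then $\cT$ and $\cS$ are even convolution kernels that depend on neither $z$ nor $\Lambda$. From now on we take
\begin{equation}\label{fugacity}
 z=z_m:=z_0+\int\cT-\int\cS ,
\end{equation}
and we put
\[
 \Sigma_h=(z-z_0)P_h-\cT_h+\cS_h,\qquad \Sigma=(z-z_0)P-\cT+\cS .
\]
The choice \eqref{fugacity} means that $\int\Sigma=0$.

Let $\sd$ be the diameter of $\{x,x',u,u'\}$, and let $\Upsilon=|x-x'|^{-4/3}+|u-u'|^{-4/3}$. The norm of $1-h$ in $L^2(\PP_{xu})$ is at most $(\kappa(x,u)/p(x-u))^{1/2}$. Since $\sqrt p$ absorbs any exponential factor, Lemma~\ref{lem-collision} gives
\begin{equation}\label{vertex}
 0\le F_h\le F\lesssim\eps\Upsilon e^{-100\sd},\qquad
 F-F_h\lesssim\eps\Upsilon e^{-100\sd}\bigl(\sqrt{\kappa(x,u)}+\sqrt{\kappa(x',u')}\bigr).
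\end{equation}
With \eqref{slow}, the first bound yields
\begin{equation}\label{TS}
 0\le\cT(x,y)\lesssim\eps e^{-2|x-y|},\qquad 0\le\cS(x,y)\lesssim\eps^2b(x-y)^3 .
\end{equation}
Hence $|z-z_0|\lesssim\eps+\eps^2/m\lesssim\eps$, and $z_0/2\le z\le2$ for large $K_0$.

\subsection{The induced interaction and the diagram estimate}

Until Section~\ref{sec-proof} we fix $s\in(0,1]$ and assume
\begin{equation}\tag{$\mathrm B_s$}
 Z(h)<\infty\quad\text{and}\quad\gamma_h(x,y)\le B_0\,b(x-y)\qquad\text{for all }h\in\cF_s\text{ and all }x,y .
\end{equation}
All fields are taken in $\cF_s$. Then \eqref{TS} holds for $\cT_h$ and $\cS_h$ as well. Put $\Gamma=\delta+B_0b$. Using \eqref{chain} and integrating the last path first, we obtain
\begin{equation}\label{gaussian}
 \int_{x_1\to y_1}\!\!d\omega_1\cdots\int_{x_n\to y_n}\!\!d\omega_n\;\sw_h(A\cup\omega_1\cup\dots\cup\omega_n)\le z^{|A|}\prod_i\Gamma(x_i-y_i).
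\end{equation}

We also need to compare two weights on a path $\omega=(\ell_1,\dots,\ell_n)$. Write $\omega_{<i}=(\ell_1,\dots,\ell_{i-1})$, and so on. If $0\le a_i\le\sw_{h_{\omega_{<i}}}(\ell_i)$ and $0\le a_i'\le\sw_{h'_{\omega_{<i}}}(\ell_i)$, then telescoping and \eqref{chain} give
\begin{equation}\label{telescope}
 \Bigl|\prod_ia_i-\prod_ia_i'\Bigr|\le\sum_i\sw_h(\omega_{<i})\,|a_i-a_i'|\,\sw_{h'_{\omega_{\le i}}}(\omega_{>i}).
\end{equation}
If $|a_i-a_i'|$ is bounded by a function of $\ell_i$, we can integrate first $\omega_{>i}$ and then $\omega_{<i}$. Each of these integrals is at most $\Gamma$.

\begin{lemma}[Induced interaction]\label{lem-induced}
There is a kernel $J\ge0$ with
\begin{equation}\label{J-bound}
 [J](\bx,\bx^*)\lesssim\eps^2\,\Omega(\bx)\Omega(\bx^*)\,b(x-x^*)^2
\end{equation}
such that $|R_{h_{\ell^*}}(\ell)-R_h(\ell)|\le J(\ell,\ell^*)$ for all $h\in\cF_s$, all $\ell^*$, and all $\ell$ outside a fixed set that is null for every bridge law.
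\end{lemma}

\begin{proof}
Let $h^t=h\,(1-tf(\ell,\cdot))$. Differentiating $\log Z(h^t)$ and using \eqref{cutting}, we find
\begin{equation}\label{logR}
 -\log R_h(\ell)=\int_0^1dt\int W(d\ell')\,\frac{f(\ell,\ell')}{1-tf(\ell,\ell')}\int_{\ell'(1)\to\ell'(0)}\sw_{h^t}(\ell'\cup\omega)\,d\omega .
\end{equation}
Suppose that a measurable $\phi(\ell,\ell^*)$ bounds $|R_{h_{\ell^*}}(\ell)-R_h(\ell)|$ for all $h\in\cF_s$ and all legs. Then
\[
 |\sw_{h_{\ell^*}}(\ell'')-\sw_h(\ell'')|\le zh(\ell'')\,(f+\phi)(\ell'',\ell^*)\qquad\text{for all }h\in\cF_s .
\]
Subtract the formulas \eqref{logR} for $h$ and $h_{\ell^*}$, and apply \eqref{telescope} to the loop, starting with $\ell'$. Every term contains the factor $h^t(\ell')$, which cancels the denominator. Since $|R-R'|\le|\log R-\log R'|$ on $(0,1]$, we conclude that $\cA(f+\phi)$ is again such a bound, where
\begin{align*}
 (\cA\phi)(\ell,\ell^*)={}&z\int f(\ell,\ell')\,\Gamma(\ell',\ell')\,\phi(\ell',\ell^*)\,W(d\ell')\\
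 &+z^2\iint f(\ell,\ell')\,\Gamma(\ell',\ell'')\,\Gamma(\ell'',\ell')\,\phi(\ell'',\ell^*)\,W(d\ell')\,W(d\ell'')
\end{align*}
and $\Gamma(\ell',\ell'')=\Gamma(\ell'(1)-\ell''(0))$. Starting from $\phi=1$, we obtain the bound $\sum_{j=1}^n\cA^jf+\cA^n1$ for every $n$.

For fixed endpoints of $\ell'$ and $\ell''$, each bridge integral in $\cA\phi$ is a composition of $f$ and $\phi$. In the second term a rank-one operator of norm one stands between them. In both cases the norm is at most $[f][\phi]$. The Gaussians in $W$ absorb the factors $\Omega$ of $\ell'$ and $\ell''$.

Take $\phi=f$. By \eqref{collision}, the endpoints of $\ell'$ are tied to $x$, and those of $\ell''$ to $x^*$, by factors $e^{-40|\cdot|}$; in the first term $\ell''=\ell'$. Each of the two singular factors is locally square integrable in these endpoints, so their product can be integrated by Cauchy--Schwarz. In the first term, and whenever a $\delta$ occurs, we obtain a factor $e^{-2|x-x^*|}$. Otherwise \eqref{slow} gives $b(x-x^*)^2$. Thus $\cA f$ satisfies \eqref{J-bound}.

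Next fix $\bx^*$, and suppose that $[\phi](\bx,\bx^*)\le\Omega(\bx)\chi(x)$ with $\chi=1$ or $\chi=b(\cdot-x^*)^2$. The same integration, now with one singular factor, and \eqref{conv} give
\[
 [\cA\phi](\bx,\bx^*)\lesssim\eps\,\Omega(\bx)\,(b^2*\chi)(x)\lesssim(\eps/m)\,\Omega(\bx)\chi(x).
\]
For large $K_0$ this is a contraction. Hence $J=\sum_{j\ge1}\cA^jf$ satisfies \eqref{J-bound}. Also $\sum_n\cA^n1\in L^2(\PP_{xu})$ for all $x,u$, so $\cA^n1\to0$ almost surely for every bridge law.
\end{proof}

Our error terms will have the following form. A \emph{diagram} consists of $n\le6$ legs $\ell_i$, running from $x_i$ to $u_i$, where $x_1=x$, together with lines and bonds.
\begin{itemize}
\item The \emph{lines} match $u_1,\dots,u_n$ bijectively with $x_2,\dots,x_n,y$. Each carries $\delta$ or $b$.
\item The \emph{bonds} join pairs of legs, and each carries $f$ or $J$. They form a simple graph with no cycle and with degrees at most two.
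\end{itemize}
The \emph{value} of the diagram is the integral of the product of these factors against $\prod_iW_{x_iu_i}(d\ell_i)$ and over all points other than $x,y$.

Its \emph{reduced value} is defined as follows. Contract each cluster of legs connected by $f$-bonds to one point of $\RR^3$, which is $x$ for the cluster of $\ell_1$. Assign $\eps$ to each $f$-bond, $\eps^2b^2$ to each $J$-bond, $b$ to each $b$-line, and $e^{-2|\cdot|}$ to each $\delta$-line. Then integrate over the points other than $x,y$.

\begin{lemma}[Diagram estimate]\label{lem-diagram}
For all $x,y$, the value of a diagram is at most a universal constant times its reduced value.
\end{lemma}

\begin{proof}
Given their endpoints, the legs are independent bridges. A chain of bonds $\phi_1,\dots,\phi_k$ contributes $\langle1,\phi_1\cdots\phi_k1\rangle\le\prod_i[\phi_i]$. Insert \eqref{collision} and \eqref{J-bound}, expand the sums of singular factors, and use each $\delta$-line to eliminate its variable $u_i$.

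Each resulting term contains a product of factors $|x_i-x_j|^{-4/3}$ over one forest, and a product of factors $|u_i-u_j|^{-4/3}$ over another. In each forest the vertices are distinct variables, and at most one is fixed: $x$ in the first, $y$ in the second. Restrict all integration variables to unit cubes. By Cauchy--Schwarz, and by integrating each forest from its leaves, the singular factors have a bounded integral, because $8/3<3$. All other factors vary by a bounded ratio on these cubes. We may therefore delete the singular factors. By the same slow variation, we may then replace each $\delta$ by $e^{-2|\cdot|}$.

After the Gaussians have absorbed the factors $\Omega$, a cluster whose endpoints have diameter $\sd$ carries a factor $e^{-100\sd}$. Choose one starting point in each cluster, taking $x$ in the first, and move the ends of all lines and $J$-bonds to it. By \eqref{slow} this costs at most $Ce^{40\sd}$ per cluster. Integrating over the other endpoints leaves the reduced value.
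\end{proof}

Since $e^{-2|\cdot|}\lesssim b$, a line carrying $\Gamma$ can be counted as a $b$-line.

\subsection{The Dyson equation}

\begin{proposition}\label{prop-dyson}
For every $h\in\cF_s$,
\begin{equation}\label{dyson}
 \gamma_h=z_0P_hG_h+\Sigma_hG_h+E_h,\qquad |E_h(x,y)|\lesssim\eps^2b(x-y).
\end{equation}
\end{proposition}

\begin{proof}
Each error term below becomes a finite sum of diagrams after applying \eqref{cutting}, \eqref{gaussian} or \eqref{telescope}. By Lemma~\ref{lem-diagram}, it is enough to find the reduced values. Define the two-path kernel
\[
 \Pi_h(u,u';y,y')=\int_{u\to y}d\omega\int_{u'\to y'}d\omega'\;\sw_h(\omega\cup\omega').
\]
From \eqref{remove}, \eqref{bonferroni} and $|z-z_0|\lesssim\eps$, we have
\begin{equation}\label{remove1}
 |\sw_h(A\cup\ell)-z_0h(\ell)\sw_h(A)|\lesssim\sw_h(A)\Bigl(\eps+\Bigl\langle\sum_{\ell''}f(\ell,\ell'')\Bigr\rangle_{h_A}\Bigr),
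\end{equation}
where $\ell''$ runs over the legs of $A$ and of the gas.

\emph{Step 1: the first collision.} Apply \eqref{remove} to the first leg $\ell$ of the path in $\gamma_h(x,y)$, and expand by the second inequality in \eqref{bonferroni}. The term $1$ gives $zP_hG_h$. The remainder has bonds $f(\ell,\ell')f(\ell,\ell'')$, so it has one cluster and reduced value $\lesssim\eps^2b(x-y)$.

In the linear term, $\ell'$ belongs either to a loop or to the open path. Remove it from the weight by \eqref{remove1}, and replace the factor $z$ of $\ell$ by $z_0$. The errors have either one bond and a factor $\eps$, or bonds $f(\ell,\ell')f(\ell',\ell'')$ on three distinct legs. They are again $O(\eps^2b)$. The two locations of $\ell'$ give the two terms of $\widehat F_h$, and we obtain
\begin{equation}\label{first}
 \gamma_h(x,y)=zP_hG_h(x,y)-\int\widehat F_h(x,x';u,u')\,\Pi_h(u,u';y,x')+O(\eps^2b(x-y)).
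\end{equation}

\emph{Step 2: separating two paths.} We have $\sw_h(\omega\cup\omega')=\sw_h(\omega)\sw_{h_\omega}(\omega')$. For the legs $\ell_i'$ of $\omega'$, take
\[
 a_i=\sw_{h_{\omega\cup\omega'_{<i}}}(\ell'_i),\qquad
 a_i'=\sw_{h_{\omega'_{<i}}}(\ell_i')\prod_{\ell\in\omega}(1-f(\ell,\ell_i')).
\]
These differ only in the factor $R$. Adding the legs of $\omega$ to the field one at a time, Lemma~\ref{lem-induced} gives $|a_i-a_i'|\le z\sum_{\ell\in\omega}J(\ell'_i,\ell)$. By \eqref{telescope},
\begin{equation}\label{separate}
 \Pi_h=\iint\sw_h(\omega)\sw_h(\omega')\prod_{\ell\in\omega,\ \ell'\in\omega'}(1-f(\ell,\ell'))\,d\omega\,d\omega'+\text{error}.
\end{equation}
The error is bounded by a term with one marked leg on each path, a $J$-bond between these legs, and four lines $\Gamma$. In particular,
\begin{equation}\label{factor}
 |\Pi_h-G_h\otimes G_h|\ \text{is bounded by such a term with bond }f+J .
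\end{equation}

\emph{Step 3: the second collision.} Insert \eqref{separate} into \eqref{first}. After the first vertex is contracted, $\omega$ runs from $x$ to $y$ and $\omega'$ runs from $x$ to $x$. We will meet two reduced values:
\begin{align*}
 I_1&=\eps^3\int b(x-v)^3\,b(v-y)\,dv,\\
 I_2&=\eps^3\iint b(x-v)^2\,b(v-v')^2\,b(x-v')\,b(v'-y)\,dv\,dv' .
\end{align*}
By \eqref{conv}, both are $\lesssim\eps^3(b^2*b)(x-y)\lesssim\eps^3m^{-1}b(x-y)\le\eps^2b(x-y)$.

The error in \eqref{separate} gives $I_2$. Expand the product in \eqref{separate} by \eqref{bonferroni}. The remainder has two distinct bonds between $\omega$ and $\omega'$. It gives $I_1$ if they share a leg. Otherwise it gives $I_2$, for either order of the bonds along $\omega'$. The term $1$ contributes $-\cT_hG_h$ to \eqref{first}.

In the linear term, each of the two paths has the form $\omega_1\cup\ell\cup\omega_2$, where $\ell$ is its marked leg. For one path after the other, we make the replacements
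\[
 \sw_h(\omega_1\cup\ell\cup\omega_2)\ \longrightarrow\ z_0h(\ell)\,\sw_h(\omega_1\cup\omega_2)\ \longrightarrow\ z_0h(\ell)\,\sw_h(\omega_1)\sw_h(\omega_2).
\]
By \eqref{remove1}, the first replacement costs a factor $\eps$ or a bond from $\ell$ to a new leg. This gives $I_1$. By \eqref{factor}, the second costs a bond between a leg of $\omega_1$ and a leg of $\omega_2$. If this bond is $f$, the reduced value is $I_2$, whichever path is treated. If it is $J$, we integrate one of its ends by \eqref{triangle} and obtain $O(\eps/m)I_2$.

What remains is $\cS_hG_h$, except that its three internal lines are $G_h$ instead of $\gamma_h$. A term in which one of them is $\delta$ has reduced value $\lesssim\eps^2e^{-2|\cdot|}*b\lesssim\eps^2b$. This proves \eqref{dyson}.
\end{proof}

\subsection{Estimates for the killed walk}

Let $X_n$ be the positions at integer times of a Brownian motion with generator $\Delta$. Given the motion, flag each of its legs $\ell$ independently with probability $1-h(\ell)$. Let $\tau\ge1$ be the index of the first flagged leg. Define
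\[
 G_h^0=\sum_{n\ge0}(z_0P_h)^n=\delta+c_h,\qquad \sH=z_0G_h^0\kappa .
\]
Then
\begin{equation}\label{hitting}
 G_h^0\phi(x)=\EE_x\sum_{n<\tau}z_0^n\phi(X_n),\qquad \sH\phi(x)=\EE_x[z_0^\tau\phi(X_\tau)],\qquad G_h^0=(1-\sH)G^0 .
\end{equation}
We measure the effect of the field by
\[
 \Phi(x,y)=\sH b_y(x)+m\theta(x-y),\qquad D(x)=\Phi(x,x)\ge m,
\]
and its local strength by
\[
 q=q_0+e^{-3|\cdot|}*q_0,\qquad q_0(x)=\int\kappa(x,u)e^{-|x-u|}\,du .
\]

\begin{lemma}[Hardy-type bounds]\label{lem-hardy}
Uniformly in $h$ and $j\ge0$,
\begin{gather}
 \Phi(x,y)\lesssim b(x-y),\qquad (z_0P)^j\Phi(\cdot,y)\lesssim\Phi(\cdot,y),\qquad e^{-2|\cdot|}*\Phi(\cdot,y)\lesssim\Phi(\cdot,y),\label{Phi1}\\
 \int b(x-v)^{5/2}\bigl(\Phi(x,v)+\Phi(v,x)\bigr)dv\lesssim m^{-1/2}D(x),\label{Phi2}\\
 G_h^0(q\,b_y)\lesssim\Phi(\cdot,y),\qquad \sH\theta_y\lesssim\theta_y,\qquad G_h^0(D\,b_y)\lesssim m^{-1}\Phi(\cdot,y).\label{hardy}
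\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: excessive functions.} Call $\phi\ge0$ excessive if $z_0P\phi\le\phi$. Then $z_0^n\phi(X_n)$ is a supermartingale, and optional stopping gives $(z_0P)^j\sH\phi\le\sH\phi\le\phi$. Indeed, the left side corresponds to stopping at the first flagged index after $j$.

The functions $c$ and $G^0\theta$ are excessive. Moreover $G^0\theta$ is comparable to $m^{-2}\theta$. The upper bound follows from Lemma~\ref{lem-conv}, and the lower bound from $P^n\theta\gtrsim\theta$ for $n\le m^{-2}$. Since $c(x)\gtrsim\jb x^{-1}$ for $|x|\le1/m$, the function $b$ is comparable to the excessive function $c+m^3G^0\theta$. This proves the first two claims in \eqref{Phi1}.

Next,
\begin{equation}\label{subord}
 e^{-2|x|}\lesssim\sum_{j\ge1}j^{-3}z_0^jp_j(x),\qquad
 b(x)^{5/2}\,1_{|x|\le1/m}\lesssim\sum_{j\ge1}j^{-3/4}z_0^jp_j(x).
\end{equation}
For the first inequality keep $j=\lceil\jb x\rceil$, and for the second keep $\jb x^2\le j\le2\jb x^2$. The first completes the proof of \eqref{Phi1}. The second bounds the part of \eqref{Phi2} with $\Phi(v,x)$ and $|x-v|\le1/m$, because $\sum_jj^{-3/4}z_0^j\lesssim m^{-1/2}$. For $|x-v|>1/m$ use $\Phi(v,x)\lesssim m\le D(x)$. The part with $\Phi(x,v)$ follows from \eqref{conv} with $\alpha=5/2$ and $j=0,1$.

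\emph{Step 2: the local term.} By \eqref{slow} and \eqref{subord},
\[
 q\,b_y\lesssim\sum_{j\ge0}(1+j)^{-3}(z_0P)^jz_0\kappa b_y .
\]
Here $(z_0P)^jz_0\kappa b_y(x)$ is the expectation of $z_0^{j+1}b_y(X_{j+1})$ on the event that leg $j+1$ is flagged. This event implies $\tau\le j+1$. By Step 1, the expectation is therefore $\lesssim\EE_x[z_0^\tau b_y(X_\tau);\tau\le j+1]$. Summing over $j$ gives $q(x)b_y(x)\lesssim\EE_x[\tau^{-2}z_0^\tau b_y(X_\tau)]$. The Markov property now yields
\[
 G_h^0(qb_y)(x)\lesssim\EE_x\Bigl[z_0^\tau b_y(X_\tau)\sum_{n<\tau}(\tau-n)^{-2}\Bigr]\lesssim\Phi(x,y).
\]

\emph{Step 3: a maximal inequality.} Let $\cM_N=\sup_v\sum_{n<N}\bar b(X_n-v)^{3/2}$. We claim that
\begin{equation}\label{maximal}
 \EE_x\sup_{N\ge1}\ z_0^N\,\theta(X_N-x)^{-1}\bigl(1+m\cM_N^2\bigr)\lesssim1 .
\end{equation}
Let $L_Q$ be the number of visits before time $N$ to a cube $Q$ in a grid of side $R\ge1$. From any starting point, the expected total number of visits to $Q$ is $O(R^2)$. The Markov property gives $\EE L_Q^8\lesssim R^{14}\EE L_Q$. Summing over $Q$, we get $\|\max_QL_Q\|_8\lesssim R^{7/4}N^{1/8}$.

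Split the sum defining $\cM_N$ into dyadic shells about $v$ of radius $R\le\sqrt N$, and the remaining region. This gives
\[
 \|\cM_N\|_8\lesssim\sum_RR^{-3/2}R^{7/4}N^{1/8}+N^{1/4}+Nm^{3/2}\lesssim N^{1/4}+Nm^{3/2}.
\]
Also $\theta(x)^{-1}\lesssim\sum_\pm e^{m(\pm x_1\pm x_2\pm x_3)/3}$, so Doob's inequality gives
\[
 \Bigl\|\max_{n\le N}\theta(X_n-x)^{-1}\Bigr\|_2\lesssim e^{2m^2N/3}.
\]
The range $j-1\le m^2N\le j$ thus contributes $O(j^2e^{-j/3})$ to \eqref{maximal}, which proves the claim. Since $\theta(X_\tau-y)\le\theta(x-y)/\theta(X_\tau-x)$, we obtain $\sH\theta_y\lesssim\theta_y$.

\emph{Step 4: the depletion term.} The constant part $m$ of $D$ contributes at most $mG^0b_y\lesssim\theta_y\le m^{-1}\Phi(\cdot,y)$. By the Markov property, the other part contributes
\[
 \EE_x\Bigl[z_0^\tau\sum_{n<\tau}b(X_\tau-X_n)\,b(X_n-y)\Bigr].
\]
One of $|u|,|v|$ is at least $|u+v|/2$, so
\[
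 b(u)b(v)\lesssim\bigl(b(u+v)\,\theta(u+v)\bigr)^{1/2}\bigl(\bar b(u)^{3/2}+\bar b(v)^{3/2}\bigr).
\]
By Cauchy--Schwarz and \eqref{maximal}, the expectation is at most a constant times
\[
 \bigl(\sH b_y(x)\bigr)^{1/2}\Bigl(\EE_x\bigl[z_0^\tau\theta(X_\tau-y)\cM_\tau^2\bigr]\Bigr)^{1/2}
 \lesssim\bigl(\sH b_y(x)\,\theta(x-y)/m\bigr)^{1/2}\le m^{-1}\Phi(x,y).\qedhere
\]
\end{proof}

\subsection{Upper bounds on the self-energy terms}

We first treat the translation-invariant part, where the choice of $z$ gives a cancellation.

\begin{proposition}\label{prop-bulk}
If $|\varphi|\le B_0b_y$, then $|G_h^0\Sigma\varphi|\lesssim\eps\theta_y$.
\end{proposition}

\begin{proof}
By \eqref{hitting} and $\sH\theta_y\lesssim\theta_y$, it suffices to show that $|\Sigma+c*\Sigma|*b\lesssim\eps\theta$. From \eqref{TS} and \eqref{conv}, $|\Sigma|*b\lesssim\eps b+\eps^2b*b\lesssim\eps\theta$. Since $\int\Sigma=0$,
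\[
 c*\Sigma(x)=\int\bigl(c(x-w)-c(x)\bigr)\Sigma(w)\,dw .
\]
The part $\Sigma-\cS$ is even and $O(\eps e^{-2|w|})$. Taking second differences and using \eqref{free}, we see that it contributes $O(\eps\jb x^{-3}e^{-m|x|/2})$, which is $O(\eps b_{5/2}(x))$.

Since $c$ is radial and decreasing, \eqref{free} with $j=0,1$ gives
\[
 |c(x-w)-c(x)|\lesssim|w|^{1/2}\bigl(b_{3/2}(x)+b_{3/2}(x-w)\bigr).
\]
As $|w|^{1/2}b(w)^3\lesssim b_{5/2}(w)$, the part $\cS$ contributes $O(\eps^2m^{-1/2}b_{3/2}(x))$. By Lemma~\ref{lem-conv}, $b_{5/2}*b\lesssim\theta$ and $b_{3/2}*b\lesssim m^{-1/2}\theta$. Hence $|c*\Sigma|*b\lesssim(\eps+\eps^2/m)\theta\lesssim\eps\theta$.
\end{proof}

For a fixed $h\in\cF_s$, let
\[
 \cN=\sup_{x,y}\frac{|\gamma_h(x,y)-c_h(x,y)|}{\Phi(x,y)} .
\]
This is finite by $(\mathrm B_s)$, because $\Phi(x,y)\ge m\,b(x-y)/2$.

\begin{proposition}\label{prop-field}
If $|\varphi|\le B_0b_y$, then $|G_h^0(\Sigma_h-\Sigma)\varphi|\lesssim(\eps/m)(1+\cN)\,\Phi(\cdot,y)$.
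\end{proposition}

\begin{proof}
\emph{Step 1: changing a vertex.} Loops with a single leg are singular with respect to open paths, and we need \eqref{field} to control them. We claim that
\begin{equation}\label{one-loop}
 \int e^{-3|x'-x|}\kappa(x',x')\,dx'\lesssim q(x).
\end{equation}
Let $\kappa^\pm(u,v)$ be the unnormalized Wiener integral of $1-h^\pm$ over half-legs from $u$ to $v$. By \eqref{field}, $\kappa$ lies between the maximum and the sum of the two composed kernels $\kappa^-p_{1/2}$ and $p_{1/2}\kappa^+$. Integrating out the free half-leg in the lower bound gives
\[
 \iint e^{-3|u-x|-|u-v|}\kappa^\pm(u,v)\,du\,dv\lesssim q(x).
\]
By the upper bound, the left side of \eqref{one-loop} is at most
\[
 \iint p_{1/2}(u-v)\bigl(e^{-3|u-x|}\kappa^-(u,v)+e^{-3|v-x|}\kappa^+(u,v)\bigr)du\,dv .
\]
Since $p_{1/2}(w)\lesssim e^{-4|w|}$, this proves \eqref{one-loop}.

The factor $\Upsilon$ is locally square integrable. Hence \eqref{vertex} and Cauchy--Schwarz give
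\begin{equation}\label{V1}
 \int e^{50\sd}(F-F_h)(x,x';u,u')\,dx'\,du\,du'\lesssim\eps\sqrt{q(x)} .
\end{equation}
The same holds if $u$ or $u'$ is set equal to $x'$ instead of being integrated; for $u'=x'$ we use \eqref{one-loop}. With $\psi(w)=|w|^{-4/3}e^{-3|w|}$, \eqref{vertex} also gives
\begin{equation}\label{V2}
 \int e^{50\sd}F(x,x';u,u')\,du\lesssim\eps\,\psi(x'-x)\,e^{-3|u'-x|},
\end{equation}
and likewise with the roles of $u$ and $u'$ exchanged.

\emph{Step 2: changing a line.} We claim that
\begin{equation}\label{line}
 \iint e^{-3|u-x|}\,|\gamma_h-c|(u,v')\,\psi(v'-v)\,du\,dv'\lesssim(1+\cN)\Phi(x,v)+b(x-v)\sqrt{q(v)} .
\end{equation}
By \eqref{hitting}, $c-c_h=\sH c+\sH$. Thus $|\gamma_h-c|\lesssim(1+\cN)\Phi+G^0\kappa$. For the first term, use \eqref{Phi1} and $\Phi(u,v')\lesssim e^{|v-v'|/2}\Phi(u,v)$. Since $e^{-3|\cdot|}*G^0\lesssim b$, the second term contributes at most a constant times
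\[
 b(x-v)\iint e^{|w-v|/2}\kappa(w,v')\psi(v'-v)\,dw\,dv' .
\]
By Cauchy--Schwarz and $\kappa\le P$, the square of this integral is at most
\[
 q(v)\iint e^{4|w-v|+|w-v'|}p(w-v')\psi(v'-v)^2\,dw\,dv'\lesssim q(v).
\]
This proves \eqref{line}.

\emph{Step 3: the two terms.} In $\cT_h-\cT$ we change the line and then the vertex. We use \eqref{V2} and \eqref{line} with $v=x$ for the line, and \eqref{V1} for the vertex. The result is
\begin{equation}\label{T-diff}
 |(\cT_h-\cT)\varphi|\lesssim\eps\bigl(\sqrt q+(1+\cN)D\bigr)b_y .
\end{equation}

In $\cS_h-\cS$ we change the two vertices and the three lines one at a time. Take $x$ as the reference point of the first vertex. For the second vertex take a starting point at which the changed line does not end, and call it $v$. This is possible because the vertex is symmetric in its two legs. By \eqref{slow}, we may move the unchanged lines and $b_y$ to the reference points; the cost is covered by the factors $e^{50\sd}$. A changed vertex is estimated by \eqref{V1}. For a changed line, \eqref{V2} at the two vertices produces the weights in \eqref{line}. With $\Psi(x,v)=\Phi(x,v)+\Phi(v,x)$, we obtain
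\[
 |(\cS_h-\cS)\varphi(x)|\lesssim\eps^2\!\int b(x-v)^2\Bigl[b(x-v)\bigl(\sqrt{q(x)}+\sqrt{q(v)}\bigr)+(1+\cN)\Psi(x,v)\Bigr]b_y(v)\,dv .
\]
By \eqref{conv}, the term with $q(x)$ is $\lesssim\eps^2m^{-1}\sqrt{q(x)}\,b_y(x)$.

For the other terms, \eqref{hardy} implies $q(v)b(x-v)\lesssim\Psi(x,v)$, and \eqref{Phi1} gives $\Psi(x,v)\lesssim b(x-v)$. So their part of the bracket is $\lesssim(1+\cN)(b\Psi)^{1/2}$. Cauchy--Schwarz, \eqref{Phi2} and \eqref{conv} yield
\[
 \int b(x-v)^{5/2}\,\Psi(x,v)^{1/2}\,b_y(v)\,dv\lesssim m^{-1/2}D(x)^{1/2}b_y(x)\le m^{-1}D(x)b_y(x).
\]
As $\eps\le m$, the difference $\cS_h-\cS$ also satisfies \eqref{T-diff}. Finally $\sqrt q\le q/m+D$, and therefore
\[
 |(\Sigma_h-\Sigma)\varphi|\lesssim\eps\,\kappa b_y+\eps(1+\cN)\,(q/m+D)\,b_y .
\]
Apply $G_h^0$, and use $G_h^0\kappa b_y=z_0^{-1}\sH b_y$ and \eqref{hardy}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo-density}}\label{sec-proof}

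\emph{Improving the bound.} Assume $(\mathrm B_s)$ and let $h\in\cF_s$. The operator $1-z_0P_h$ is invertible on bounded functions, so \eqref{dyson} can be written as
\[
 \gamma_h-c_h=G_h^0(\Sigma_h+E_h)+G_h^0\Sigma\gamma_h+G_h^0(\Sigma_h-\Sigma)\gamma_h .
\]
We have $|\Sigma_h|+|E_h|\lesssim\eps e^{-2|\cdot|}+\eps^2b$. By \eqref{conv}, the first term is thus $O(\eps\theta)$. The other two are covered by Propositions~\ref{prop-bulk} and~\ref{prop-field}, with $\varphi=\gamma_h(\cdot,y)$. Since $\theta\le\Phi/m$, we get $\cN\lesssim(\eps/m)(1+\cN)$. As $\cN$ is finite, it follows for large $K_0$ that
\begin{equation}\label{improved}
 |\gamma_h-c_h|\lesssim(\eps/m)\,\Phi .
\end{equation}
Recall that $c_h\le B_0b/4$ and $\Phi\lesssim b$. After enlarging $K_0$ once more, we conclude that $(\mathrm B_s)$ implies $\gamma_h\le B_0b/2$ for all $h\in\cF_s$.

\emph{Continuity in $s$.} The hypothesis holds for $s=\min(1,z_0/z)$, by domination by the ideal gas at fugacity $z_0<1$. Suppose it holds for some $s<1$, and let $h\in\cF_s$ and $t>0$. Replacing $h$ by $(1+t)h$ multiplies the weight of a configuration with $N$ legs by $\sum_n\binom Nnt^n$.

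By \eqref{cutting} and \eqref{gaussian}, the sum over $n$ ordered distinct legs in $Z(h)$ is at most $n!\,C_\Lambda^nZ(h)$. The corresponding sum in $Z(h)\gamma_h(x,y)$ is at most $(n+1)!\,C_\Lambda^{n+1}Z(h)$. Here $C_\Lambda$ depends on neither $h$ nor $s$. Also $Z((1+t)h)\ge Z(h)$. For $t\le1/(2C_\Lambda)$ we obtain
\[
 Z((1+t)h)<\infty,\qquad \gamma_{(1+t)h}\le\gamma_h+C_\Lambda't\le B_0b/2+C'_\Lambda t .
\]
The kernel vanishes outside $\Lambda\times\Lambda$, and on that set $b(x-y)$ is bounded below. Hence $(\mathrm B_{s'})$ holds for $s'=\min(1,(1+t)s)$, with some $t>0$ independent of $s$. Finitely many such steps prove $(\mathrm B_1)$, and with it \eqref{improved} for all fields. Only the number of steps depends on $\Lambda$.

\emph{Conclusion.} Applying $(\mathrm B_1)$ to the fields $t1_\Lambda$, $0<t\le1$, and undoing the scaling gives finiteness of the partition function and \eqref{thm-decay}. For $h=1_{\Lambda_L}$, \eqref{improved} gives
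\[
 |\gamma_h(x,y)-c(x-y)|\lesssim\eps\theta(x-y)+\EE_xz_0^\tau+(c-c_h)(x,y).
\]
The last two terms are bounded. For fixed $x-y$, they tend to zero as the distance from $x\in\Lambda_L$ to the boundary tends to infinity, uniformly in $L$. This follows by comparison with a ball about $x$ and dominated convergence. We obtain \eqref{thm-kernel}. Since $c(0)=(4\pi)^{-3/2}g_{3/2}(z_0)$, averaging the diagonal over $\Lambda_L$ gives \eqref{thm-density}. \qed

%%%%%%%%%%%%%%%%%%%%%
\section{The critical-temperature bound}\label{sec-temperature}
%%%%%%%%%%%%%%%%%%%%%

We now use the density criterion of \cite[Section II]{SU}, with $z_m$ in place of a fugacity below one.

\begin{proof}[Proof of Theorem~\ref{theo-temperature}]
Write $\xi=a\rho^{1/3}$ and $Z_0=\zeta(3/2)=2.612\ldots$. First suppose that $C_*\xi\le\vartheta\le1$. Then
\[
 2\rho^{1/3}\le\beta^{-1/2}\le4\rho^{1/3},
\]
so $\eps\le4\xi\le4\vartheta/C_*$. Also $\beta\ge\beta_0$ if $\rho_0$ is small. Choose $m=\vartheta/4$. This is allowed in Theorem~\ref{theo-density} when $C_*\ge16K_0$.

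Integrating the bound $g_{1/2}(e^{-\alpha})\le\sqrt{\pi/\alpha}$ over $0<\alpha<m^2$ gives $g_{3/2}(e^{-m^2})\ge Z_0-2\sqrt\pi\,m$. By \eqref{thm-density}, if $C_*\ge40C_0$, then
\[
 \liminf_{L\to\infty}\lambda^3\varrho_{\Lambda_L,\beta}(z_m)\ge Z_0-\frac{\sqrt\pi}2\,\vartheta-\frac{\vartheta}{10}\ge Z_0-\vartheta .
\]
On the other hand,
\[
 \lambda^3\rho=Z_0(1+\vartheta)^{-3/2}\le Z_0(1-\vartheta/2)<Z_0-\vartheta .
\]
The finite-volume density increases with $z$ wherever the partition function is finite. Hence $\varrho_{\Lambda_L,\beta}(z_L)\to\rho$ forces $z_L<z_m$ for all large $L$. Now \eqref{thm-decay} gives
\[
 \gamma_{\Lambda_L,\beta}(x,y;z_L)\le64\,C_0\,\rho\,\exp\bigl(-\vartheta\rho^{1/3}|x-y|/8\bigr).
\]
This is \eqref{decay} with the stated constants, for $C_*=\max(16K_0,64C_0)$.

The range $\vartheta>1$ lies far from the transition and is already known. By \cite[Theorem 1.1]{NNSS}, for every $\eta>0$ and all sufficiently small $\rho$, the bound \eqref{decay} holds whenever $\vartheta>(C_{\rm H}+\eta)\sqrt\xi$. We take $\eta=1$ and decrease $\rho_0$ so that this result applies and $(C_{\rm H}+1)\sqrt\xi<1$.

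Thus \eqref{decay} holds throughout \eqref{range}. It excludes off-diagonal long-range order at all these temperatures, which proves \eqref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} P. Arnold and G. Moore, BEC transition temperature of a dilute homogeneous imperfect Bose gas, \emph{Phys. Rev. Lett.} 87 (2001), 120401.

\bibitem{Baym} G. Baym, J.-P. Blaizot, M. Holzmann, F. Lalo\"e and D. Vautherin, The transition temperature of the dilute interacting Bose gas, \emph{Phys. Rev. Lett.} 83 (1999), 1703.

\bibitem{BFF} A. Bovier, G. Felder and J. Fr\"ohlich, On the critical properties of the Edwards and the self-avoiding walk model of polymer chains, \emph{Nucl. Phys. B} 230 (1984), 119--147.

\bibitem{BFS} D. C. Brydges, J. Fr\"ohlich and A. D. Sokal, A new proof of the existence and nontriviality of the continuum $\varphi^4_2$ and $\varphi^4_3$ quantum field theories, \emph{Comm. Math. Phys.} 91 (1983), 141--186.

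\bibitem{Ginibre} J. Ginibre, Some applications of functional integration in statistical mechanics, in \emph{Statistical Mechanics and Quantum Field Theory} (Les Houches, 1970), Gordon and Breach, 1971.

\bibitem{Huang} K. Huang, Transition temperature of a uniform imperfect Bose gas, \emph{Phys. Rev. Lett.} 83 (1999), 3770.

\bibitem{KPS} V. A. Kashurnikov, N. V. Prokof'ev and B. V. Svistunov, Critical temperature shift in weakly interacting Bose gas, \emph{Phys. Rev. Lett.} 87 (2001), 120402.

\bibitem{LY} T. D. Lee and C. N. Yang, Low-temperature behavior of a dilute Bose system of hard spheres. I. Equilibrium properties, \emph{Phys. Rev.} 112 (1958), 1419.

\bibitem{MP} M. Michelen and W. Perkins, Analyticity for classical gasses via recursion, \emph{Comm. Math. Phys.} 399 (2023); arXiv:2008.00972.

\bibitem{NNSS} P. T. Nam, T. T. Nguyen, I. Stuhl and Y. Suhov, A refined upper bound on the critical temperature for dilute Bose gases, arXiv:2611.21916 (2026).

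\bibitem{NZZ} P. T. Nam, R. Zhu and X. Zhu, $\Phi^4_3$ theory from many-body quantum Gibbs states, arXiv:2502.04884 (2025).

\bibitem{OAI} OpenAI, Bose--Einstein condensation at positive temperature in the dilute hard-sphere gas, preprint (October 2026), \texttt{github.com/openai/math}.

\bibitem{SU} R. Seiringer and D. Ueltschi, Rigorous upper bound on the critical temperature of dilute Bose gases, \emph{Phys. Rev. B} 80 (2009), 014502; arXiv:0904.0050.

\end{thebibliography}

\end{document}
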